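\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\tR}{\widetilde R}
\newcommand{\tB}{\widetilde B}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
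\DeclareMathOperator{\ran}{ran}

\begin{document}
\title[Products of interacting random matrices]
{Universality at arbitrary coupling: singular values for products of interacting random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider any number of complex rectangular random matrices that interact through an arbitrary non-commutative polynomial potential. The interaction need not be small, quadratic or exactly solvable. Assuming that the operator norms stay bounded and that each factor has a hard edge, we prove that the smallest singular values of a product of these matrices have a universal limit. The potential enters only through one scale factor, which we compute. For distinct factors the limit is the Meijer G-kernel process of Kuijlaars and Zhang. Square factors may also be repeated. The limit then depends on the pattern of repetitions, and for the square of a matrix we show that it is not the Meijer G-kernel process. For even, uniformly convex potentials we verify all the hypotheses. When the first factor is not repeated, we also prove that the sine kernel describes the singular values at every point of the bulk.
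\end{abstract}
\maketitle

\section{Introduction}

The squared singular values of a product of independent complex Gaussian matrices form a determinantal point process \cite{AKW,AIK}, and this has made their local behaviour accessible. At the origin, which is a hard edge, Kuijlaars and Zhang \cite{KZ} discovered the family of Meijer G-kernels. In the bulk and at the soft edge Liu, Wang and Zhang \cite{LWZ} found the sine and Airy kernels. Meijer G-kernels also occur in the Cauchy matrix chain \cite{BGS,BB}, and they are expected to define a universality class.

Akemann and Strahov \cite{AS} asked how much of this theory depends on its two basic assumptions, that the factors are Gaussian and that they are independent. Motivated by Osborn's model of QCD with chemical potential \cite{Osborn}, they solved an ensemble of two Gaussian factors with a bilinear coupling. For every fixed coupling they found the same hard edge kernel as for independent factors. Later work treated strong coupling \cite{AS2}, couplings through deterministic matrices \cite{Liu,ACLS}, and a special coupling of several factors \cite{AS3}. In each case the interaction is chosen so that group integrals restore a determinantal structure.

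No such structure is available for a general interaction. Figalli and Guionnet \cite{FG} proved local universality for Hermitian several-matrix models at small coupling. Beyond that regime, even the convergence of the global distribution is open in general \cite{GMS}; see \cite{Jekel,JNP} for convex potentials. For matrices with independent non-Gaussian entries, the hard edge of one matrix was treated by Tao and Vu \cite{TV}, and the bulk of polynomials in independent Wigner matrices in \cite{Poly}. As far as we know, the published results on local singular value statistics of products of coupled matrices are confined to solvable couplings.

In this paper both assumptions are removed together. The factors have joint density proportional to $\exp[-N\re\Tr V]$, where $V$ is any non-commutative polynomial that keeps their norms bounded. We prove that the hard edge of a product does not depend on $V$, apart from an explicit scale, provided each factor has a hard edge itself. So no such coupling, however strong, changes the Meijer G-kernel. We also allow the extreme form of dependence in which a factor is repeated. The limit is still universal, but it can be a different one. For instance, the square of a Ginibre matrix and the product of two independent ones have the same global law \cite{AGT} and different hard edges. For powers of a single Gaussian matrix we know only of order-of-magnitude estimates \cite{HT}. Finally, we prove sine kernel universality for the product at a fixed point of the bulk.

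The proofs have three ingredients. First, we extract independent noise of fixed strength from the coupled model. The idea of reversing the heat flow is due to Erd\H{o}s, P\'ech\'e, Ram\'irez, Schlein and Yau \cite{EPRSY}. We apply it to the logarithm of the density, using the calculus of trace polynomials \cite{Cebron,DHK,Jekel}. Second, we apply the inverse of the product to a few random vectors, revealing one preimage at a time. The conditional law of the factors stays explicit, even when a factor is queried on its own earlier answers. This scheme is in the spirit of Bolthausen's conditioning \cite{Bolthausen}, and its single step uses ingredients familiar from Maltsev and Osman \cite{MO}. The passage from random vectors to singular values follows \cite{TV,SST}. Third, in the bulk we use multiplicative noise, and adapt the steepest descent analysis of the deformed GUE \cite{Johansson,Shcherbina,CNV} along the curves of Biane \cite{Biane}.

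Section \ref{SecModel} defines the ensembles and Section \ref{SecResults} states the results. The proofs occupy Sections \ref{SecNoise}--\ref{SecBulk} and Appendix \ref{AppExamples}.

\section{Coupled complex random matrices}\label{SecModel}

Let $X=(X_1,\ldots,X_m)$, where $X_j$ is a complex $n_j\times n_j'$ matrix. The differences $n_j-N$ and $n_j'-N$ are fixed non-negative integers, and $N\to\infty$. When forming polynomials we pad all matrices with zeros to a common square size, so that every word makes sense. We write $\tr=N^{-1}\Tr$, and $\BB_r=\{X:\max_j\|X_j\|\le r\}$ for the operator norm ball. A \textit{Ginibre matrix} has independent standard complex Gaussian entries multiplied by $N^{-1/2}$.

\begin{defn}
Let $V$ be a fixed non-commutative polynomial in the $X_j$, the $X_j^*$, and finitely many deterministic matrices of norm at most one. The matrices $X_1,\ldots,X_m$ are \textit{$V$-coupled} if their joint law is
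\begin{equation}\label{Model}
Z_N^{-1}\exp\left[-N\re\Tr V(X)\right]dX,\qquad Z_N<\infty.
\end{equation}
\end{defn}

\begin{defn}
A \textit{product} is a matrix
\begin{equation}\label{Product}
Y=X_{j_1}X_{j_2}\cdots X_{j_L},
\end{equation}
where $X_{j_l}$ has size $(N+\nu_{l-1})\times(N+\nu_l)$ and $\nu_0=0$. A matrix may occur more than once if it is square. The \textit{shape} of the product consists of $(j_1,\ldots,j_L)$ and $(\nu_1,\ldots,\nu_L)$. We denote the eigenvalues of $YY^*$ by $y_1\le\cdots\le y_N$.
\end{defn}

The $y_i$ are almost surely positive, since $\det YY^*$ is a polynomial in the entries that does not vanish at rectangular identity matrices. We use two conditions.
\begin{itemize}
\item[(A)] There is $R_0$ such that $\PP(X\in\BB_{R_0})\to1$.
\item[(B)] The moments $\tr u(X)$, where $u$ runs over the words in the $X_j$ and $X_j^*$, converge jointly in distribution.
\end{itemize}
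The limits in (B) are the moments $\tau(u(x))$ of bounded operators $x_1,\ldots,x_m$ with respect to a tracial state $\tau$. We allow $\tau$ to be random. Then (B) is only a matter of notation: under (A) every subsequence has a further subsequence on which (B) holds, and our results apply along any such subsequence.

The hard edge will be described by the quantities
\begin{equation}\label{RhoTheta}
\rho_j=\lim_{\eps\downarrow0}\tau\left(\frac{\eps}{x_j^*x_j+\eps^2}\right),\qquad
\theta_{ij}=\lim_{\eps\downarrow0}\tau\left(\frac{\eps}{x_i^*x_i+\eps^2}\,\frac{\eps}{x_jx_j^*+\eps^2}\right).
\end{equation}
We will see that under (A) and (B) the first limit always exists, and that the second exists when $\rho_i,\rho_j>0$. The number $2\rho_j/\pi$ is the limiting density of singular values of $X_j$ at the origin, so $\rho_j>0$ says that $X_j$ has a hard edge. The number $\theta_{ij}$ measures the overlap of the small singular vectors of $X_i$ and $X_j$.

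\begin{prop}\label{PropExamples}
(a) Condition (A) holds for $V=\sum_j(X_j^*X_j)^d+W$, where $d\ge2$ and $W$ is any polynomial of degree less than $2d$ in the $X_j,X_j^*$.

(b) Suppose that $V$ has scalar coefficients, that $V(-X)=V(X)$, and that $\re\Tr V(X)-\kappa\sum_j\Tr X_j^*X_j$ is convex for some $\kappa>0$ and all $N$. Then (A) holds, every subsequential limit $\tau$ is non-random, and $\rho_j\ge\sqrt\kappa$ for all $j$.
\end{prop}

After a rescaling by $\sqrt N$, the ensemble of \cite{AS} has $V=\alpha(X_1X_1^*+X_2^*X_2)-2\delta X_1X_2$ with $\delta\ge0$ and $\alpha-\delta=1$. It belongs to class (b). So does any positive definite quadratic form in any number of matrices, plus terms $\lambda(X_j^*X_j)^d$ with arbitrary $\lambda\ge0$.

\section{Statement of results}\label{SecResults}

\subsection{The hard edge scaling limit}
Our main result is the following.

\begin{thm}\label{ThmHard}
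For every shape there is a random sequence $0<\xi_1\le\xi_2\le\cdots$ of finite numbers, tending to infinity, with the following property. Let $X$ be $V$-coupled and satisfy (A) and (B). Let $Y$ be a product of the given shape, and suppose that $\rho_{j_1},\ldots,\rho_{j_L}>0$ almost surely. Then
\begin{equation}\label{Scale}
\fc=\rho_{j_1}\,\theta_{j_1j_2}\theta_{j_2j_3}\cdots\theta_{j_{L-1}j_L}\,\rho_{j_L}
\end{equation}
is positive and finite, and for every $k$
\begin{equation}\label{HardLimit}
N^{L+1}(y_1,\ldots,y_k)\longrightarrow\fc^{-1}(\xi_1,\ldots,\xi_k)
\end{equation}
in distribution. The convergence is joint with that in (B), and $(\xi_i)$ is independent of $\tau$.

If $j_1,\ldots,j_L$ are distinct, the $\xi_i$ form the determinantal point process with the Meijer G-kernel
\begin{equation}\label{Meijer}
\int_0^1G^{1,0}_{0,L+1}\left(\begin{matrix}-\\0,-\nu_1,\ldots,-\nu_L\end{matrix}\,\Big|\,ux\right)
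G^{L,0}_{0,L+1}\left(\begin{matrix}-\\\nu_1,\ldots,\nu_L,0\end{matrix}\,\Big|\,uy\right)du.
\end{equation}
\end{thm}

For every shape the proof constructs $(\xi_i^{-1})$ as a limit of spectra of explicit finite matrices. The positivity of the $\rho_j$ cannot be omitted: a Ginibre matrix shifted by $2I$ is of the form \eqref{Model} and has no small singular values. For convex potentials no further hypothesis is needed.

\begin{cor}\label{CorConvex}
Let $V$ be as in Proposition \ref{PropExamples}(b), and let $Y$ be any product. There are constants $\fc_N$, bounded away from $0$ and $\infty$, such that $\fc_NN^{L+1}(y_1,\ldots,y_k)\to(\xi_1,\ldots,\xi_k)$ in distribution for every $k$.
\end{cor}

The hard edge limit of \cite{AS}, read as convergence in distribution, is the special case of two factors and quadratic $V$. Repeating a factor does change the limit.

\begin{prop}\label{PropSquare}
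Consider square factors and $s\downarrow0$. For the shape of $X_1X_2$ we have $\PP(\xi_1\le s)=O(s\log(1/s))$. For the shape of $X_1^2$ we have $\PP(\xi_1\le s)\ge c\sqrt s$ with $c>0$. In particular the two limits are not rescalings of each other.
\end{prop}

\subsection{The bulk scaling limit}

\begin{thm}\label{ThmBulk}
Let $X$ be $V$-coupled and satisfy (A) and (B). Let $Y$ be a product in which the index $j_1$ occurs only once, and let $\sigma$ be the limiting empirical measure of $y_1,\ldots,y_N$. Almost surely, $\sigma$ has a density $p$ on $(0,\infty)$ that is locally H\"older continuous with exponent $1/3$. Let $y_*>0$ and suppose that $p(y_*)>0$ almost surely. Then the points $N(y_i-y_*)$ converge in distribution to a point process which, given $\sigma$, is determinantal with kernel
$$
\frac{\sin\bigl(\pi p(y_*)(\xi-\zeta)\bigr)}{\pi(\xi-\zeta)}.
$$
\end{thm}

There is no averaging over $y_*$, and no assumption on the $\rho_j$.

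\begin{rem}
We do not treat the soft edge, the critical hard edges with $\rho_j=0$, real matrices, or the bulk when the first factor is repeated.
\end{rem}

\subsection{Independent noise inside a coupled model}
Both theorems start from the next statement. When $n_1=N$, let $g_s$ be the Brownian motion on $GL(N,\C)$ defined by the It\^o equation
\begin{equation}\label{GLBM}
dg_s=\tfrac12\,dB_s\,g_s+\Bigl(\frac18+\frac{n_1'}{4N}\Bigr)g_s\,ds,\qquad g_0=I,
\end{equation}
where $B_s$ is a Hermitian Brownian motion whose entries have variance $s/N$.

\begin{prop}\label{PropNoise}
Let $X$ be $V$-coupled and satisfy (A). There is $t\in(0,1]$, independent of $N$, for which the law of $X$ is within $o(1)$ in total variation of the law of each of the following tuples:
\begin{itemize}
\item[(a)] $(A_1+\sqrt t\,G_1,\ldots,A_m+\sqrt t\,G_m)$, with independent Ginibre matrices $G_j$;
\item[(b)] $(g_tA_1,A_2,\ldots,A_m)$, provided $n_1=N$.
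\end{itemize}
In each case $A$ is a random tuple with a density supported in $\BB_{R_0+1}$, independent of the noise. Its law is different in the two cases.
\end{prop}

Below, $C$ and $c$ denote positive constants independent of $N$.

\section{Proof of Proposition \ref{PropNoise}}\label{SecNoise}

In case (a), let $E_\alpha$ run over the matrices $e_{ab}/\sqrt2$ and $ie_{ab}/\sqrt2$ in each of the $m$ factors, and let $\partial_\alpha$ be the derivative in the direction $E_\alpha$. In case (b), let $E_\alpha$ run over an orthonormal basis of the Hermitian $N\times N$ matrices, and let $\partial_\alpha$ be the derivative along the vector field $\delta X_1=\frac12E_\alpha X_1$. In both cases put
$$
\cL=-\frac1{2N}\sum_\alpha\partial_\alpha^*\partial_\alpha,\qquad
\cB(U,U')=\frac N2\sum_\alpha\partial_\alpha U\,\partial_\alpha U',
$$
with adjoints taken with respect to Lebesgue measure. In case (a), $\cL=\frac1{2N}\sum\partial_\alpha^2$ generates the addition of $\sqrt s\,G$. In case (b), $\cL=\frac1{2N}\sum\partial_\alpha^2+\frac{n_1'}{2N}\partial_0$, where $\partial_0$ is the derivative along $\delta X_1=\frac12X_1$, and $\cL$ generates $X_1\mapsto g_sX_1$. Both diffusions are reversible with respect to Lebesgue measure. Both are driven by $N^{-1/2}\sum E_\alpha b_\alpha(s)$, with standard Brownian motions $b_\alpha$.

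The function $e^{-N^2U(s)}$ solves the backward equation $(\partial_s+\cL)\varphi=0$ if and only if
\begin{equation}\label{HJ}
\partial_sU=-\cL U+\cB(U,U).
\end{equation}
We solve \eqref{HJ} approximately, starting from $U_0=\re\tr V$.

\subsection{A norm on trace polynomials}
Our letters are the $X_j$, the $X_j^*$, the deterministic matrices in $V$ and their adjoints, and the coordinate projections of ranks $n_j$ and $n_j'$. A \textit{monomial} is a formal product $\sm=\tr u_1\cdots\tr u_q$ of traces of non-empty words, of lengths $\ell_1,\ldots,\ell_q$. Set
$$
d=\sum_i\ell_i,\qquad S=\sum_i\ell_i^3,\qquad \Pi=\prod_i\ell_i^{-2},\qquad \|\sm\|_*=S\,\Pi.
$$
We call $d$ the degree. For formal linear combinations put $\|\sum c_\sm\sm\|_*=\sum|c_\sm|\,\|\sm\|_*$.

Summing over the $E_\alpha$ that belong to one factor gives
\begin{equation}\label{CutJoin}
\begin{split}
\sum_\alpha\Tr(E_\alpha uE_\alpha^*v)&=\Tr(P'u)\Tr(Pv),\\
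\sum_\alpha\Tr(E_\alpha u)\Tr(E_\alpha^*v)&=\Tr(P'uPv),
\end{split}
\end{equation}
where $P,P'$ are coordinate projections. In case (a) the analogous sums without the star vanish. These rules define $\cL$ and $\cB$ on formal combinations. Let $e=0$ in case (a) and $e=2$ in case (b).

In $\frac1{2N}\sum\partial_\alpha^2\sm$, each ordered pair of letter positions contributes at most one monomial. If both positions lie in one trace, of length $\ell$, that trace is \textit{cut} into two of lengths $\ell'+\ell''=\ell+e$, with coefficient at most $1$. Otherwise two traces of lengths $\ell,\ell'$ are \textit{joined} into one of length $\ell+\ell'+e$, with coefficient at most $N^{-2}$. In $\cB(\sm,\sm')$, each pair of positions, one in each monomial, contributes at most one join, with coefficient at most $1$.

\begin{lem}\label{LemNorm}
If $\sm,\sm'$ have degrees $d,d'$, then
$$
\|\cL\sm\|_*\le C(d+N^{-2}d^4)\|\sm\|_*,\qquad
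\|\cB(\sm,\sm')\|_*\le C(d+d')\|\sm\|_*\|\sm'\|_*.
$$
\end{lem}

\begin{proof}
A cut, or a join inside $\sm$, multiplies $S$ by at most $C$. A cut multiplies $\Pi$ by $\ell^2/(\ell'\ell'')^2$. Given the first position and $\ell'$, there are boundedly many second positions, and $\sum_{\ell'+\ell''=\ell+e}\ell^2/(\ell'\ell'')^2\le C$. So the cuts contribute at most $Cd\|\sm\|_*$. There are at most $d^2$ joins, and each multiplies $\Pi$ by at most $d^2$. Finally, $\partial_0$ multiplies $\sm$ by at most $d$. This proves the first bound.

For the second, let $\ell$ and $\ell'$ run over the trace lengths of $\sm$ and $\sm'$. Then
\begin{align*}
\|\cB(\sm,\sm')\|_*&\le C\,\Pi\Pi'\sum\ell\ell'\,\frac{\ell^2\ell'^2}{(\ell+\ell')^2}\bigl(S+S'+(\ell+\ell')^3\bigr)\\
&\le C\,\Pi\Pi'\sum\bigl(S\ell\ell'^3+S'\ell^3\ell'+\ell^3\ell'^3(\ell+\ell')\bigr)\\
&\le 2C(d+d')\,SS'\,\Pi\Pi'.\qedhere
\end{align*}
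\end{proof}

Define the Taylor coefficients of the solution of \eqref{HJ} by
$$
(k+1)U_{k+1}=-\cL U_k+\sum_{a+b=k}\cB(U_a,U_b).
$$
If $U_0$ has degree $D$, then $U_k$ has degree at most $(D+2)(k+1)-2$. Let $K=\lfloor\sqrt N\rfloor$. For $k\le K$ the term $N^{-2}d^4$ in Lemma \ref{LemNorm} is at most $Cd$, and the factor $k+1$ cancels the degree:
$$
\|U_{k+1}\|_*\le C\Bigl(\|U_k\|_*+\sum_{a+b=k}\|U_a\|_*\|U_b\|_*\Bigr).
$$
Comparison with the analytic solution of $u=\|U_0\|_*+Cz(u+u^2)$ gives $\|U_k\|_*\le C^{k+1}$ for $k\le K$.

Since $\|\sm\|_*\ge4^{-d}$, on $\BB_{R_0+2}$ we have
$$
|\sm(X)|+\Bigl\|N\sum_\alpha E_\alpha\,\partial_\alpha\sm(X)\Bigr\|\le C^d\|\sm\|_*.
$$
Indeed, the matrix on the left is a sum of at most $d$ words multiplied by traces. Put $U(s)=\sum_{k\le K}s^kU_k$, which is a real function of $X$. Its error in \eqref{HJ} is
$$
\mathcal E(s)=\partial_sU+\cL U-\cB(U,U)=s^K\cL U_K-\sum_{a,b\le K,\ a+b\ge K}s^{a+b}\cB(U_a,U_b).
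$$
Hence there is $t_0>0$ such that, on $\BB_{R_0+2}$ and for $s\le t_0$,
\begin{equation}\label{Approx}
|\mathcal E(s)|\le C2^{-K},\qquad \Bigl\|N\sum_\alpha E_\alpha\,\partial_\alpha U(s)\Bigr\|\le C.
\end{equation}

\subsection{Removing the cut-off}
Let $\varphi_s=e^{-N^2U(s)}$, let $X_s$ be the diffusion started at $x$, and let $\zeta$ be its exit time from the interior of $\BB_{R_0+2}$. By It\^o's formula, up to time $\zeta$ the ratio $\varphi_s(X_s)/\varphi_0(x)$ equals $\exp(-N^2\int_0^s\mathcal E)$ times an exponential martingale. Girsanov's theorem and \eqref{Approx} give, for $t\le t_0$ and any event $\mathcal A\subset\{\zeta>t\}$ determined by time $t$,
\begin{equation}\label{Girsanov}
\E_x\left[\varphi_t(X_t);\mathcal A\right]=(1+o(1))\,\varphi_0(x)\,\widetilde\PP_x(\mathcal A),
\end{equation}
uniformly in $x$ and $\mathcal A$. Under $\widetilde\PP_x$ the driving noise has an additional drift of operator norm at most $C$.

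Under both $\PP_x$ and $\widetilde\PP_x$, up to time $\zeta$, each factor is a martingale $\mathcal M_s$ plus a drift of norm at most $C$. For unit vectors $u,v$, the quadratic variation of $\re u^*\mathcal M_sv$ is at most $Cs/N$. A union bound over a net of $C^N$ pairs $(u,v)$ shows the following, if $t$ is a small enough constant. For $x\in\BB_{R_0+1}$, with probability at least $1-e^{-N}$, every factor moves by less than $1$ in norm during $[0,t]$.

Let $\psi=\varphi_t1_{\BB_{R_0+1}}$. Taking this event as $\mathcal A$ in \eqref{Girsanov} gives
\begin{equation}\label{Lower}
(e^{t\cL}\psi)(x)\ge(1-o(1))\,\varphi_0(x),\qquad x\in\BB_{R_0}.
\end{equation}
Next take $\mathcal A=\{\zeta>t\}$, integrate over $x$, and use reversibility. We obtain
$$
(1-e^{-N})\int\psi\le\int\varphi_t(y)\,\PP_y(\zeta>t)\,dy\le(1+o(1))Z_N.
$$
Let $A$ have density $\psi/\int\psi$. By reversibility, after time $t$ the diffusion started at $A$ has density $e^{t\cL}\psi/\int\psi$. On $\BB_{R_0}$ this is at least $(1-o(1))\varphi_0/Z_N$, by \eqref{Lower}. Together with (A), this proves the Proposition.\qed

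\section{Proof of Theorem \ref{ThmHard} and its consequences}\label{SecHard}

\subsection{Reduction to shifted Ginibre matrices}\label{SubReduction}
By Proposition \ref{PropNoise}(a) we may assume that $X_j=A_j+\sqrt t\,G_j$. Along a subsequence the moments of $A$ converge in distribution, and by Skorokhod's representation we may assume that they converge almost surely. We condition on $A$. It then suffices to prove \eqref{HardLimit} for a bounded deterministic sequence $A$ whose moments converge to those of a tuple $a$. The resulting limit is expressed through $\tau$ alone, so it does not depend on the subsequence.

By asymptotic freeness \cite{AGZ}, $x_j=a_j+\sqrt t\,\mathsf g_j$, where the $\mathsf g_j$ are free circular elements, free from the algebra $\mathcal N$ generated by $a$. We use the standard subordination formula \cite{MS,Zhong}. It states that the conditional expectation onto $\mathcal N$ satisfies
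\begin{equation}\label{Subord}
E_{\mathcal N}\begin{pmatrix}-i\eps&x_j\\x_j^*&-i\eps\end{pmatrix}^{-1}
=\begin{pmatrix}-i\omega&a_j\\a_j^*&-i\omega\end{pmatrix}^{-1},
\end{equation}
where $\omega>0$ is the unique solution of
\begin{equation}\label{Omega}
\frac\eps\omega+t\,\tau\bigl((a_j^*a_j+\omega^2)^{-1}\bigr)=1.
\end{equation}
As $\eps\downarrow0$, $\omega$ decreases to some $\eta_j\ge0$, and $\rho_j=\lim(\omega-\eps)/t=\eta_j/t$. For the factors of $Y$ we therefore have $\eta_j>0$. Put
$$
r_j=(a_j^*a_j+\eta_j^2)^{-1},\qquad\tilde r_j=(a_ja_j^*+\eta_j^2)^{-1},
$$
so that $t\tau(r_j)=1$. We claim that
\begin{equation}\label{ThetaFormula}
\theta_{ij}=\eta_i\eta_j\,\tau(r_i\tilde r_j)+\delta_{ij}\frac{|\tau(a_jr_j^2)|^2}{\tau(r_j^2)}.
\end{equation}
For $i\ne j$ this follows from \eqref{Subord}, because $x_i$ and $x_j$ are free over $\mathcal N$. For $i=j$, drop the index and apply \eqref{Subord} to $x+z$, $z\in\C$:
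$$
\tau\bigl[(x+z)^*((x+z)(x+z)^*+\eps^2)^{-1}\bigr]=\tau\bigl[(a+z)^*((a+z)(a+z)^*+\omega^2)^{-1}\bigr].
$$
The derivative $\partial_{\bar z}$ of the left side at $z=0$ is the expression whose limit defines $\theta_{jj}$. By \eqref{Omega} and the implicit function theorem, $\omega$ is smooth in $(\eps,z)$ near $(0,0)$, where $\partial_{\bar z}\omega^2=-\tau(ar^2)/\tau(r^2)$. Differentiating the right side gives \eqref{ThetaFormula}. In particular $0<\fc<\infty$.

For large $N$ there is $\eta_{j,N}\to\eta_j$ such that $t\tr R_j=1$, where
$$
R_j=(A_j^*A_j+\eta_{j,N}^2)^{-1},\qquad\tR_j=(A_jA_j^*+\eta_{j,N}^2)^{-1}.
$$

\subsection{Revealing one preimage}
Let $B$ be a deterministic $n\times n'$ matrix with $n\ge n'$. Let $\cO\subset\C^{n'}$ and $\cI\subset\C^n$ be subspaces of dimensions $r$ and $r+n-n'$, and let $S:\cO\to\cI$ be linear. For an $n\times n'$ matrix $M$, write $M_{\cI,\cO}:\cO^\perp\to\cI^\perp$ for its compression, which is square. Let $\PP_{\cI,\cO,S}$ be the law under which $M|_\cO=S$ and $M|_{\cO^\perp}$ has density proportional to
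$$
|\det M_{\cI,\cO}|^{2r}\exp\Bigl[-\frac Nt\bigl\|(M-B)|_{\cO^\perp}\bigr\|_{HS}^2\Bigr].
$$
For $r=0$ this is the law of $B+\sqrt t\,G$. Almost surely the preimage $M^{-1}\cI$ equals $\cO$.

Now enlarge $\cI$ to $\cI'=\cI\oplus\C f$. Almost surely $M^{-1}\cI'=\cO'=\cO\oplus\C w$, where $w\perp\cO$ is a unit vector. We give $w$ a uniformly random phase. Put $b=Mw\in\cI'$ and $S'=M|_{\cO'}$, and let $\tB:\cO^\perp\to\cI'^\perp$ be the compression of $B$.

\begin{lem}\label{LemExact}
Given $(w,b)$, the law of $M$ is $\PP_{\cI',\cO',S'}$. The pair $(w,b)$ has density proportional to
\begin{equation}\label{wbDensity}
\dist(b,\cI)^{2r}\,e^{-\frac Nt\|b-Bw\|^2}D(w),\qquad
D(w)=\E\bigl|\det(\tB|_{w^\perp}+\sqrt t\,G)\bigr|^{2r+2},
\end{equation}
on the product of the unit sphere of $\cO^\perp$ and $\cI'$.
\end{lem}

\begin{proof}
The compression $\widetilde M:\cO^\perp\to\cI'^\perp$ has one more column than rows, and $w$ spans its kernel. The change of variables from $\widetilde M$ to its kernel and $\widetilde M|_{w^\perp}=M_{\cI',\cO'}$ has Jacobian proportional to $|\det M_{\cI',\cO'}|^2$. By block triangularity,
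$$
|\det M_{\cI,\cO}|=\dist(b,\cI)\,|\det M_{\cI',\cO'}|.
$$
The Gaussian weight splits into a factor for $Mw$ and a factor for $M|_{\cO'^\perp}$. Both claims follow.
\end{proof}

We now let $N\to\infty$, with $r$ and $n-n'$ fixed and $n'=N+O(1)$. All the data are deterministic and may depend on $N$ arbitrarily. Assume that $\|B\|\le C$, and that $t\tr R=1$ for $R=(B^*B+\eta^2)^{-1}$ with some $\eta\ge c$. Let $P$ be the orthogonal projection onto $\cO^\perp$, and define on $\C^n$ the inner product
\begin{equation}\label{InnerProduct}
\langle f,f'\rangle_\cO=\frac{\eta^2}t\,f^*(BPB^*+\eta^2)^{-1}f'.
\end{equation}
Let $f_1,\ldots,f_p$ be a basis of $\cI'$ such that $f_1,\ldots,f_{p-1}$ span $\cI$. Write $\sqrt N\,b=\sum_sh_sf_s$.

\begin{lem}\label{LemStep}
Suppose that the matrix $(\langle f_s,f_{s'}\rangle_\cO)$ converges to a positive definite matrix $\cG$.
\begin{itemize}
\item[(i)] For deterministic matrices $Q$ and vectors $v$ of bounded norm, $w^*Qw-t\tr(QR)\to0$ and $v^*w\to0$ in probability.
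\item[(ii)] The vector $h$ converges in distribution to the law on $\C^p$ with density proportional to $|h_p|^{2r}e^{-h^*\cG h}$.
\end{itemize}
\end{lem}

\begin{proof}
We compare \eqref{wbDensity} with a Gaussian law. Let $(z,\beta)\in\cO^\perp\times\cI'$ have density proportional to $e^{-Nq(z,\beta)}$, where
$$
q(z,\beta)=t^{-1}\bigl(\|\beta-Bz\|^2+\eta^2\|z\|^2\bigr).
$$
Complete the square in $z$. We find that $\beta$ has density proportional to $e^{-N\langle\beta,\beta\rangle_\cO}$, and that $z=z_0+R_\cO PB^*\beta$. Here $R_\cO$ is the inverse of $PB^*BP+\eta^2$ on $\cO^\perp$, and $z_0$ is centred Gaussian with covariance $\frac tNR_\cO$, independent of $\beta$. The matrix $R_\cO-R$ has bounded rank and bounded norm. Hence $\|z_0\|^2=1+O_\PP(N^{-1/2})$, and $\|\beta\|=O_\PP(N^{-1/2})$.

Let $\mathbb Q$ be the law of $(w,b)=(z,\beta)/\|z\|$. Statement (i) holds under $\mathbb Q$ by Chebyshev's inequality. Statement (ii) holds under $\mathbb Q$ without the factor $|h_p|^{2r}$. All moments of $h$ are bounded under $\mathbb Q$, since the negative moments of $\|z\|$ are bounded.

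In polar coordinates, $\mathbb Q$ has density proportional to $q(w,b)^{-d}$, where $d=\dim\cO^\perp+p=N+O(1)$. So the density of the law \eqref{wbDensity} with respect to $\mathbb Q$ is proportional to
\begin{equation}\label{Weight}
|h_p|^{2r}\,\chi(q(w,b))\,D(w),
\end{equation}
where $\chi(s)$ is $s^de^{-Ns}$ divided by its maximum. We examine the last two factors.

We have $q(w,b)=q(z,\beta)/\|z\|^2=s_0+O_\PP(N^{-1})$, where $s_0=q(z_0,0)/\|z_0\|^2$. The variable $s_0$ is independent of $\beta$, and $s_0=1+O_\PP(N^{-1/2})$. The function $\chi$ is $C\sqrt N$-Lipschitz. Therefore $\chi(q(w,b))=\chi(s_0)+o_\PP(1)$, and $\E\chi(s_0)\ge c$.

For $D$ we use the duality formula for a square matrix $B'$,
$$
\E|\det(B'+\sqrt t\,G)|^{2s}=\E\prod_{l=1}^s\det(B'^*B'+u_l),
$$
where the $u_l$ are the eigenvalues of $tZ^*Z$ and $Z$ is an $s\times s$ matrix with entries distributed like those of $G$; see \cite{Grela}. It follows by writing the determinants as Grassmann integrals and applying a Hubbard--Stratonovich transformation. For $B'=\tB|_{w^\perp}$, Cramer's rule gives
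$$
\det(B'^*B'+u)=\det(\tB\tB^*+u)\;u\,w^*(\tB^*\tB+u)^{-1}w.
$$
Thus, up to a factor independent of $w$,
$$
D(w)=\int\prod_{l=1}^{r+1}u_l\,w^*(\tB^*\tB+u_l)^{-1}w\;\pi(du),
$$
where $\pi$ is the probability measure on $(0,\infty)^{r+1}$ with density proportional to $\prod_{l<l'}(u_l-u_{l'})^2\prod_le^{-Nu_l/t}\det(\tB\tB^*+u_l)$. The integrand lies in $(0,1]$.

The function $-u/t+N^{-1}\log\det(\tB\tB^*+u)$ is concave, uniformly so on bounded intervals, and its derivative at $\eta^2$ is $O(1/N)$. So $\pi$ concentrates at $(\eta^2,\ldots,\eta^2)$, and uniformly in $w$
$$
D(w)=\bigl(\eta^2\,w^*(\tB^*\tB+\eta^2)^{-1}w\bigr)^{r+1}+o(1).
$$
This is bounded above and below. By (i) under $\mathbb Q$, it differs from a deterministic number by $o_\PP(1)$.

Consequently the normalised weight \eqref{Weight} is bounded in $L^2(\mathbb Q)$, which gives (i). Up to an error tending to zero in $L^1(\mathbb Q)$, it is $|h_p|^{2r}$ times a variable independent of $\beta$. This gives (ii).
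\end{proof}

\subsection{Exploring the product}
Fix $k$, and let $W_0$ be an $N\times k$ Ginibre matrix independent of $X$. Set
$$
\Gamma_N^{(k)}=(\fc N^L)^{-1}\,W_0^*(YY^*)^{-1}W_0.
$$

\begin{prop}\label{PropProbe}
The matrix $\Gamma_N^{(k)}$ converges in distribution to a matrix $\Gamma^{(k)}$ whose law depends only on $k$ and the shape. Almost surely $\Gamma^{(k)}$ has simple spectrum.
\end{prop}

\begin{proof}
Put $j_0=0$ and $Y_l=X_{j_1}\cdots X_{j_l}$. Define
$$
\kappa_{0j}=\rho_j^2,\qquad\kappa_{ij}=\theta_{ij}\rho_j/\rho_i,\qquad
\gamma_l^2=N^l\kappa_{j_0j_1}\cdots\kappa_{j_{l-1}j_l},
$$
so that $\gamma_L^2=\fc N^L$.

\textit{The procedure.} We reveal the preimages $Y_l^{-1}(\ran W_0)$ for $l=1,\ldots,L$. For each $j$ we keep a list of \textit{inputs} $f$, spanning the current space $\cI$ of $X_j$. We also keep a matrix $W_j$ whose columns are the \textit{outputs} $w$, an orthonormal basis of the current space $\cO$. Submitting an input means performing the step of Lemma \ref{LemExact} with $B=A_j$.

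Rectangular factors need a convention. If $n_j>n_j'$, the first $n_j-n_j'$ inputs form the initial space $\cI$ and produce no output. If $n_j<n_j'$, we complete $X_j$ to a square matrix by appending independent centred Gaussian rows with entries of variance $t/N$. This does not change $R_j$. We then first submit the vectors $\sqrt t\,e$, where $e$ runs over the coordinate vectors of the new rows. These auxiliary inputs are orthonormal for \eqref{InnerProduct} and orthogonal to all other inputs. With them included in $\cI$, the space $\cO$ is the preimage under the original $X_j$ of the span of the other inputs.

Stage $l$ starts from a matrix $F_{l-1}$ whose $k+\nu_{l-1}$ columns are a basis of $Y_{l-1}^{-1}(\ran W_0)$, with $F_0=W_0$. It submits the columns of $\kappa_{j_{l-1}j_l}^{-1/2}F_{l-1}$ to $X_{j_l}$, one at a time. We stop if an input lies in the span of the earlier ones; it will be seen that this has probability $o(1)$.

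Each input is a function of what has been revealed. By Lemma \ref{LemExact} and induction, given the past, the factors are independent and each has a law $\PP_{\cI,\cO,S}$. This remains true when the input is built from earlier outputs of the same factor.

Let $j=j_l$. The vectors $h$ of Lemma \ref{LemStep} obtained so far for $X_j$, padded with zeros, are the columns of a matrix $T$ with $\sqrt NX_jW_j=(f_1,f_2,\ldots)T$. We define $F_l$ and small matrices $\Phi_l,\Lambda_l$ satisfying
\begin{equation}\label{Bookkeeping}
F_l=W_{j_l}\Phi_l,\qquad Y_lF_l=\gamma_l^{-1}W_0\Lambda_l,
\end{equation}
starting from $\Phi_0=\Lambda_0=I_k$. When $W_j$ acquires new columns, the earlier $\Phi$'s are padded with zero rows.
\begin{itemize}
\item If $X_j$ is square, $T$ is upper triangular. Let $\Phi_l$ consist of the last $k+\nu_l$ columns of $T^{-1}$, and let $\Lambda_l=\Lambda_{l-1}$.
\item Otherwise $X_j$ occurs only once. Delete from $T$ the rows of any auxiliary inputs. Let $\Phi_l=I$ and $\Lambda_l=\Lambda_{l-1}T$.
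\end{itemize}
In both cases \eqref{Bookkeeping} holds, and $F_l$ is a basis of $Y_l^{-1}(\ran W_0)$.

\textit{The induction.} We prove two statements by induction over the individual submissions.

(I) For any two columns $w_{i,s}$, $w_{i',s'}$ of $W_i$, $W_{i'}$, and any deterministic $Q$ of bounded norm,
$$
w_{i,s}^*Qw_{i',s'}-\delta_{ii'}\delta_{ss'}\tr(QC_i)\to0
$$
in probability, where $C_0=I$ and $C_i=tR_i$ for $i\ge1$.

(II) The vectors $h$ obtained so far converge jointly in distribution to a limit that has a density and depends only on $k$ and the shape.

Initially (I) is the law of large numbers. Consider a submission to $X_j$. Write $\eta=\eta_{j,N}$. The Woodbury formula turns \eqref{InnerProduct} into
$$
\langle f,f'\rangle_\cO=\frac{\eta^2}t\,f^*\tR_jf'
+\frac1t\,f^*\tR_jA_jW_j\,(W_j^*R_jW_j)^{-1}\,W_j^*A_j^*\tR_jf'.
$$
By (I), $W_j^*R_jW_j\to t\tau(r_j^2)I$. Moreover, $W_j^*A_j^*\tR_jw_{i,s}$ tends to zero if $i\ne j$, and to $t\tau(r_j^2a_j^*)$ times the $s$-th coordinate vector if $i=j$. Using \eqref{ThetaFormula} and $\rho_j=\eta_j/t$, we obtain
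\begin{equation}\label{Gram}
\langle w_{i,s},w_{i',s'}\rangle_\cO\to\delta_{ii'}\delta_{ss'}\kappa_{ij}.
\end{equation}
The inputs were normalised precisely to cancel $\kappa_{ij}$. So the Gram matrix of the non-auxiliary inputs of $X_j$ is, up to $o_\PP(1)$, a leading submatrix of the matrix with blocks
$$
1(j_{l'-1}=j_{l''-1})\,\Phi_{l'-1}^*\Phi_{l''-1},\qquad j_{l'}=j_{l''}=j,\quad l',l''\le l.
$$
This is a function of the earlier vectors $h$ in which $A$ and $t$ do not appear. In the limit it is almost surely positive definite. Indeed, for each $i$, the matrices $\Phi_{l'}$ with $j_{l'}=i$ placed side by side form an identity matrix or the inverse of an invertible triangular matrix.

Lemma \ref{LemStep} holds for arbitrary deterministic sequences. It therefore holds uniformly when the Gram matrix stays in a compact set of positive definite matrices, and we may apply it conditionally on the past. Part (i) extends (I) to the new output. Part (ii) extends (II), since the limiting conditional density $|h_p|^{2r}e^{-h^*\cG h}$ depends continuously on $\cG$. This completes the induction.

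\textit{Conclusion.} In the limit every $\Lambda_l$ has rank $k$ almost surely. Only a rectangular factor needs checking. There $T$ is a $(k+\nu_{l-1})\times(k+\nu_l)$ matrix of staircase form whose free entries have a density. Every matrix of this size is such a staircase matrix times a unitary one. So $\Lambda_{l-1}T$ has rank $k$ for some, and hence for almost every, value of the free entries.

For $v\in\C^k$ we have $v^*W_0^*(YY^*)^{-1}W_0v=\min\{\|F\|^2:YF=W_0v\}$. By \eqref{Bookkeeping} this gives
$$
\Gamma_N^{(k)}=\bigl(\Lambda_L(\Phi_L^*\Phi_L)^{-1}\Lambda_L^*\bigr)^{-1}.
$$
The convergence now follows from (II).

Given the earlier stages, $\Gamma^{(k)}$ is a rational function of the real and imaginary parts of the entries drawn at stage $L$. Its range contains every positive definite matrix. This follows from Cholesky factorisation for a square last factor, and from the remark on staircase matrices otherwise. So its discriminant is almost surely non-zero.
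\end{proof}

\subsection{From random vectors to singular values}
Let $S_N=(\fc N^{L+1}YY^*)^{-1}$ and $\mathsf G=\sqrt NW_0$. Then $\mathsf G$ has standard complex Gaussian entries, and $\Gamma_N^{(k)}=\mathsf G^*S_N\mathsf G$.

By the Paley--Zygmund inequality, $\Gamma_N^{(1)}\ge\frac12\Tr S_N$ with conditional probability at least $1/8$. So $\Tr S_N$ is tight, by Proposition \ref{PropProbe}. Next,
$$
\E\Bigl[\bigl\|k^{-1}S_N^{1/2}\mathsf G\mathsf G^*S_N^{1/2}-S_N\bigr\|_{HS}^2\Bigm|S_N\Bigr]=\frac{(\Tr S_N)^2}k.
$$
Write $\lambda(\cdot)$ for the decreasing sequence of eigenvalues, padded with zeros, as an element of the Banach space $c_0$. By Weyl's inequality, $\lambda(\Gamma_N^{(k)}/k)-\lambda(S_N)\to0$ in probability as $k\to\infty$, uniformly in $N$. The Prokhorov metric on laws on $c_0$ is complete. Therefore $\lambda(\Gamma^{(k)}/k)$ converges in distribution as $k\to\infty$, and $\lambda(S_N)$ converges to the same limit $(s_1,s_2,\ldots)$ as $N\to\infty$. This limit depends only on the shape.

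We claim that all $s_i$ are almost surely positive. Suppose that $s_{q+1}=0$ with positive probability. Then there are $K$ and $c>0$ such that, for every $\eps>0$ and all large $N$, with probability at least $c$ we can write $S_N=S'+S''$ with
$$
\operatorname{rank}S'\le q,\qquad S',S''\ge0,\qquad\|S''\|\le\eps,\qquad\Tr S''\le K.
$$
Take $k=q+2$. On this event $\mathsf G^*S''\mathsf G$ is within $O_\PP(\sqrt{\eps K})$ of a scalar matrix. So the two smallest eigenvalues of $\Gamma_N^{(k)}$ are within $O_\PP(\sqrt{\eps K})$ of each other. Letting $N\to\infty$ and then $\eps\to0$ contradicts the simplicity of the spectrum of $\Gamma^{(k)}$.

Setting $\xi_i=1/s_i$ proves \eqref{HardLimit}. To identify the limit we may take $A=0$ and $t=1$, so that $\fc=1$. If the indices are distinct, $Y$ is then a product of independent Ginibre matrices. By \cite[Theorem 5.3]{KZ}, the correlation kernel of the points $N^{L+1}y_i$ converges to \eqref{Meijer}, uniformly on compact subsets of $(0,\infty)^2$. Theorem \ref{ThmHard} is proved.\qed

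\subsection{Proof of Corollary \ref{CorConvex}}
Define $\fc_N$ by $\E\exp(-\fc_NN^{L+1}y_1)=\E\exp(-\xi_1)$. By Proposition \ref{PropExamples}(b), every subsequence has a further subsequence along which \eqref{HardLimit} holds with a non-random $\fc\in(0,\infty)$. Along it $\fc_N\to\fc$, by strict monotonicity of the Laplace transform. The Corollary follows.\qed

\subsection{Proof of Proposition \ref{PropSquare}}
For $L=2$ and $\nu_1=\nu_2=0$, the kernel \eqref{Meijer} is $O(\log(1/x))$ on the diagonal as $x\downarrow0$. This gives the first bound.

For the second, take $X_1$ to be a Ginibre matrix. Let $\varsigma$ be its smallest singular value, with unit singular vectors $X_1v=\varsigma u$. Then $v^*X_1^{-2}u=\varsigma^{-2}u^*v$, so $y_1\le\varsigma^4/|u^*v|^2$. The variable $N^2\varsigma^2$ is standard exponential \cite{Edelman}. By unitary invariance it is independent of $N|u^*v|^2$, which is asymptotically standard exponential. Hence $\PP(\xi_1\le s)\ge c\sqrt s$.\qed

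\section{Proof of Theorem \ref{ThmBulk}}\label{SecBulk}

\subsection{A biorthogonal ensemble}
Relabel so that $j_1=1$. By Proposition \ref{PropNoise}(b) we may assume that $Y=g_tY_0$, where $Y_0$ is the same product formed from $A$. We condition on $A$. Almost surely $Y_0Y_0^*$ is invertible with simple spectrum, and its norm is bounded. Replacing $Y_0$ by $(Y_0Y_0^*)^{1/2}$ does not change the singular values of $Y$.

By \eqref{GLBM}, $Y_s=g_sY_0$ satisfies $d(Y_s^*Y_s)=Y_s^*dB_sY_s+\gamma Y_s^*Y_s\,ds$ with a bounded constant $\gamma$. By second order perturbation theory, the logarithms $x_i$ of the eigenvalues satisfy
\begin{equation}\label{Dyson}
dx_i=\frac{db_i}{\sqrt N}+\frac1N\sum_{j\ne i}\frac{e^{x_i}}{e^{x_i}-e^{x_j}}\,ds+\gamma'\,ds,
\end{equation}
with another bounded constant $\gamma'$. Put $a_i=x_i(0)+\gamma't$, so that $\max a_i\le C$.

Up to the shift, \eqref{Dyson} is the Doob transform of non-colliding Brownian motions by $\det[e^{(i-1)x_j}]$, which is an eigenfunction of the Laplacian; see \cite{JOC}. Its edge limits for general initial data are studied in \cite{Mir}. By the Karlin--McGregor formula, the points $x_i=\log y_i$ at time $t$ have density proportional to
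$$
\det\bigl[e^{(i-1)x_j}\bigr]\det\bigl[\mathsf p(x_i-a_j)\bigr],\qquad
\mathsf p(x)=\sqrt{\frac N{2\pi t}}\,e^{-Nx^2/2t}.
$$
Let $\Pi(w)=\prod_l(e^w-e^{a_l})$ and $\ell_j(w)=\prod_{l\ne j}(e^w-e^{a_l})/(e^{a_j}-e^{a_l})$. With $w=u_0+iv$ and any $u_0\in\R$, define
$$
Q_j(y)=\sqrt{\frac N{2\pi t}}\int_\R e^{N(w-y)^2/2t}\,\ell_j(w)\,dv.
$$
Then $Q_j$ is a polynomial in $e^y$ of degree $N-1$, and
\begin{equation}\label{Biorth}
\int_\R\mathsf p(y-a)Q_j(y)\,dy=\ell_j(a).
\end{equation}
Since $\ell_j(a_i)=\delta_{ij}$, the ensemble is determinantal \cite{Borodin} with kernel $K_N(x,y)=\sum_j\mathsf p(x-a_j)Q_j(y)$.

\subsection{The saddle point curve}
For $z=u+iv$ put
$$
H(z)=z+\frac tN\sum_j\frac{e^z}{e^z-e^{a_j}},\qquad
I(u,v)=\frac1N\sum_j\frac1{2(\cosh(u-a_j)-\cos v)},
$$
and $J=tI\sin v/v$. Direct computation gives, for $0<v<\pi$,
\begin{equation}\label{HBounds}
\begin{gathered}
\im H=v(1-J),\qquad\re H'\ge1-tI\cos v,\qquad|H'-1|\le tI,\\
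\partial_v\log J\le\cot v-1/v\le-v/3,\qquad J\le t/v^2.
\end{gathered}
\end{equation}
Let $v(u)=\inf\{v>0:J(u,v)\le1\}$. This function is continuous and at most $1$. It is positive exactly where $tI(u,0)>1$, which is a finite union of bounded intervals containing all the $a_j$ and lying to the left of $\max a_j+2$. If $v(u)\le v\le1$ and $v>0$, then $tI\le v/\sin v$, and so
\begin{equation}\label{HPrime}
\re H'\ge1-v\cot v\ge v^2/3,\qquad|H'|\le3.
\end{equation}

The function $\chi(u)=H(u+iv(u))$ is real. Where $v(u)>0$, implicit differentiation gives
\begin{equation}\label{Curve}
v'=-\frac{\im H'}{\re H'},\qquad\chi'=\frac{|H'|^2}{\re H'}\ge\frac{v^2}3.
\end{equation}
Where $v(u)=0$ we have $H'=1-tI\ge0$, with isolated zeros. So $\chi$ is an increasing homeomorphism of $\R$. Define
$$
p_N(\chi(u))=\frac{v(u)}{\pi t}.
$$
By \eqref{HPrime} and \eqref{Curve}, $|dv/d\chi|\le3/v^2$. Hence the functions $p_N$ are uniformly bounded, uniformly H\"older with exponent $1/3$, and supported in $(-\infty,C]$.

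We show that $p_N$ approximates the global density. Fix an integer $k\ge1$. By \eqref{Biorth} and the residue theorem,
\begin{align*}
\frac1N\int e^{kx}K_N(x,x)\,dx&=\frac{e^{k^2t/2N}}N\sum_je^{ka_j}\ell_j(a_j+kt/N)\\
&=\frac{e^{k^2t/2N}}{N(e^{kt/N}-1)}\,\frac1{2\pi i}\oint e^{kz}\frac{\Pi(z+kt/N)}{\Pi(z)}\,dz\\
&=\frac1{2\pi ikt}\oint e^{kH(z)}\,dz+O(1/N).
\end{align*}
The contour is the boundary of $\{\re z\le\max a_j+2,\ |\im z|\le2\}$. Deform it to the curves $u\pm iv(u)$ and integrate by parts. The last contour integral, with its prefactor, becomes
$$
-\frac1{\pi kt}\int e^{k\chi(u)}\,dv(u)=\int e^{kx}p_N(x)\,dx.
$$

The drift in \eqref{Dyson} is the gradient of a concave function on the Weyl chamber. So the solution at time $t$ is a $\sqrt{t/N}$-Lipschitz function of the driving path in the Cameron--Martin norm. By the Gaussian Poincar\'e inequality, $N^{-1}\sum f(x_i)$ has conditional variance at most $t\|f'\|_\infty^2/N^2$.

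By the Arzel\`a--Ascoli theorem and Skorokhod's representation, we may pass to a subsequence and assume that $p_N\to\tilde p$ locally uniformly, almost surely. Apply the method of moments, in the variable $y=e^x$, to the measures $N^{-1}e^xK_N(x,x)\,dx$. With the variance bound it shows that $\sigma$ has density $p(y)=\tilde p(\log y)/y$ on $(0,\infty)$. This proves the first statement of the Theorem.

\subsection{Steepest descent}
Let $x_*=\log y_*$, $u_0=\chi^{-1}(x_*)$ and $v_0=v(u_0)$. Then $v_0\to\pi t\tilde p(x_*)>0$. From now on constants may depend on this limit. In particular $|u_0-x_*|\le C$. Put
$$
\phi(z)=\re\frac{(z-x_*)^2}{2t}+\frac1N\log|\Pi(z)|,\qquad z_0=u_0+iv_0.
$$
Locally $\phi$ is the real part of an analytic function with derivative $(H-x_*)/t$.

Consider the curve $z(u)=u+i\max(v(u),v_0)$. It is uniformly Lipschitz by \eqref{HPrime} and \eqref{Curve}. At almost every point, either $H(z(u))$ is real or the curve is horizontal. Hence
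$$
\frac d{du}\phi(z(u))=\frac{\re H(z(u))-x_*}t,\qquad\frac d{du}\re H(z(u))\ge\frac{v_0^2}3.
$$
It follows that
\begin{equation}\label{ZDescent}
\phi(z(u))-\phi(z_0)\ge c(u-u_0)^2.
\end{equation}

On the vertical line through $z_0$ we have $\partial_v\phi=-v(1-J)/t$ and $J(u_0,v_0)=1$. The bound on $\partial_v\log J$ in \eqref{HBounds} gives, for $|v|\le\pi$,
\begin{equation}\label{WDescent}
\phi(u_0+iv)-\phi(z_0)\le-c(|v|-v_0)^2.
\end{equation}
For $|v|>\pi$ let $\bar v=\dist(v,2\pi\mathbb Z)$. By the periodicity of $\Pi$, $\phi(u_0+iv)=\phi(u_0+i\bar v)-(v^2-\bar v^2)/2t$. So \eqref{WDescent} holds for all real $v$.

Let $\Sigma$ be the positively oriented boundary of the region between $z(u)$ and its complex conjugate. The function
$$
z\mapsto e^{-N(z-x)^2/2t}\,\frac{\Pi(w)}{\Pi(z)}\,\frac1{e^{w-z}-1}
$$
has residue $e^{-N(a_j-x)^2/2t}\ell_j(w)$ at $a_j$. For $w=u_0+iv$, its only other pole inside $\Sigma$ is $w-2\pi ik$, when $|v-2\pi k|<v_0$ for an integer $k$. Therefore
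\begin{align*}
\frac{2\pi t}NK_N(x,y)={}&\sum_{k\in\mathbb Z}\int_{|v-2\pi k|<v_0}e^{\frac N{2t}[(w-y)^2-(w-2\pi ik-x)^2]}\,dv\\
&+\frac1{2\pi i}\int_\R dv\oint_\Sigma e^{\frac N{2t}[(w-y)^2-(z-x)^2]}\frac{\Pi(w)}{\Pi(z)}\frac{dz}{e^{w-z}-1}.
\end{align*}

Take $x=x_*+\xi/N$ and $y=x_*+\zeta/N$, with $\xi,\zeta$ bounded. The terms with $k\ne0$ are $O(e^{-cNk^2})$, because $v_0\le1$. By \eqref{ZDescent} and \eqref{WDescent}, the integrand of the double integral is at most
$$
\frac{C\exp\bigl[C|u-u_0|-cN(u-u_0)^2-cN(|v|-v_0)^2\bigr]}{\min\bigl\{1,\ |u-u_0|+\dist(v,\pm v_0+2\pi\mathbb Z)\bigr\}}.
$$
So the double integral is $O(N^{-1/2})$. The term $k=0$ is elementary, and we obtain
$$
\frac1NK_N\Bigl(x_*+\frac\xi N,x_*+\frac\zeta N\Bigr)
=e^{(\xi-\zeta)(u_0-x_*)/t}\,\frac{\sin\bigl((\xi-\zeta)v_0/t\bigr)}{\pi(\xi-\zeta)}+O(N^{-1/2}).
$$
The exponential factor cancels in determinants. Thus, given $A$, the points $N(x_i-x_*)$ converge to the sine process of density $\tilde p(x_*)$. Finally $y_i-y_*=y_*(x_i-x_*)+O((x_i-x_*)^2)$ and $p(y_*)=\tilde p(x_*)/y_*$. The limit is expressed through $\sigma$, so it does not depend on the subsequence. Theorem \ref{ThmBulk} is proved.\qed

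\appendix
\section{Proof of Proposition \ref{PropExamples}}\label{AppExamples}

(a) H\"older's inequality for traces shows that $Z_N<\infty$. The law \eqref{Model} is stationary for the Langevin equation
$$
dX_j=-\Bigl(\frac d2X_j(X_j^*X_j)^{d-1}+Q_j(X)\Bigr)ds+dG_j(s).
$$
Here $G_j(s)$ are Ginibre Brownian motions, and the $Q_j$ are compressions of polynomials of degree at most $2d-2$. With probability tending to one, $\|G_j(s)\|\le C$ for all $j$ and $s\le1$. Put $z(s)=\max_j\|X_j(s)-G_j(s)\|$. Testing the equation against top singular vectors shows that, on this event, the upper right derivative of $z$ satisfies
$$
z'\le-\frac d2z^{2d-1}+C(1+z)^{2d-2}.
$$
Since $2d-1>1$, $z(1)$ is bounded by a constant that does not depend on $z(0)$. Stationarity gives (A).

(b) By the Bakry--\'Emery criterion \cite{AGZ}, functions of $X$ that are $1$-Lipschitz in the Hilbert--Schmidt norm have Gaussian concentration with variance $O(1/N)$. By evenness $\E X_j=0$. Applying concentration to $\re u^*X_jv$ on a net gives (A). Normalised traces of words are $O(N^{-1/2})$-Lipschitz on $\BB_{R_0}$, so every subsequential limit is non-random.

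Pass to such a subsequence, and fix $j$ and $\eps>0$. Put $\rho(\eps)=\tau(\eps(x_j^*x_j+\eps^2)^{-1})$. Let $\mathcal R$ be the $2\times2$ block of
$$
\begin{pmatrix}-i\eps&X_j\\X_j^*&-i\eps\end{pmatrix}^{-1}
$$
that corresponds to the first row and the first column of $X_j$. The law of $X$ is invariant under simultaneous conjugation by unitary matrices acting on the first $N$ coordinates. So the diagonal entries of $\E\mathcal R$ tend to $i\rho(\eps)$. The off-diagonal entries are odd in $X$ and have mean zero. By concentration, $\mathcal R\to i\rho(\eps)I_2$ in probability.

Let $X'$ be $X_j$ without its first row and column, and let $v$ be the first column of $X_j$ without its first entry. The Schur complement formula gives
$$
-\im(\mathcal R^{-1})_{22}=\eps+v^*\eps(X'X'^*+\eps^2)^{-1}v.
$$
Conjugation by $\operatorname{diag}(-1,1,\ldots,1)$ fixes $X'$ and reverses $v$. So $v$ is centred given $X'$. By the Brascamp--Lieb inequality, $\E[v^*Qv\mid X']\le\kappa^{-1}\tr Q$ for every $Q\ge0$ that depends only on $X'$. Interlacing and Fatou's lemma now give
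$$
\frac1{\rho(\eps)}\le\eps+\frac{\rho(\eps)}\kappa.
$$
The limit $\rho_j$ exists by Section \ref{SubReduction}. Letting $\eps\downarrow0$ yields $\rho_j\ge\sqrt\kappa$.\qed

\end{document}
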